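\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Refl}{Refl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Gd}{\check{G}}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
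\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\begin{document}

\title{Convolution and tensors on moduli of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a convolution product for holonomic $D$-modules, modulo negligible ones, on the stack of $G$-bundles on a curve, for every semisimple group $G$. The resulting category is Tannakian. We identify its simple objects with the indecomposable summands of Gauss--Manin sheaves with semisimple coefficients on the moduli space of local systems, and deduce an algebraic Bochner principle for this space. For adjoint groups and genus at least three all Tannaka groups are connected. In large genus we determine them for the cohomology of the universal local system. For simple groups this shows that every algebraic tensor field on the moduli space is built from the symplectic form.
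\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a complex abelian variety. The transform of Laumon and Rothstein (\cite{La}, \cite{Ro}) identifies $D$-modules on $A$ with quasi-coherent sheaves on the moduli space of rank one local systems on $A$. Groechenig (\cite{Gr}) combined the case of an elliptic curve with the McKay correspondence, and obtained equivalences of Langlands type for five infinite families of moduli spaces of parabolic local systems.

In the abelian case there is more than an equivalence of categories. The group law defines a convolution, which the transform turns into the tensor product. Kr\"amer--Weissauer (\cite{KW}) and Schnell (\cite{Sch}) showed that holonomic objects, modulo those whose transform vanishes generically, form a Tannakian category under convolution. The analogue for tori goes back to Gabber--Loeser (\cite{GL}). Every holonomic module thus acquires a Galois group, and many applications of the transform pass through these groups.

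Now let $X$ be a smooth connected projective complex curve of genus $g\geq 2$, and $G$ a semisimple group with Langlands dual $\Gd$. The Geometric Langlands correspondence (\cite{GLC}) provides a non-abelian Laumon--Rothstein transform. The stack $\Bun$ of $G$-bundles has no group law. We show that the theory of convolution nevertheless survives.

Fix a connected component $\M$ of the moduli stack of irreducible $\Gd$-local systems, with its de Rham algebraic structure. A holonomic module $F$ on $\Bun$ has a transform $LF$, which is a perfect complex on $\M$. We call $F$ \emph{negligible} if $LF$ vanishes generically, and we put $\Ll F=H^0(LF)^{\vee\vee}$. Let $\Refl(\M)$ be the category of reflexive sheaves, with the reflexive hull of the tensor product as monoidal structure. Our first result is proved as Theorem \ref{thm:tannaka}.

\begin{thm}\label{thm:main}
The negligible modules form a Serre subcategory of the category of holonomic $D$-modules on $\Bun$. The quotient $\Pp$ carries a convolution product which makes it a Tannakian category over $\CC$, and for which
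$$\Ll:\Pp\to\Refl(\M)$$
is a fully faithful tensor functor.
\end{thm}

The simple objects of $\Pp$ can be described without reference to $\Bun$. Let $\N$ be a holonomic module on a power $X^I$ and $V$ a representation of $\Gd^I$. The spaces $H^k_{dR}(X^I,\N\otimes V_\sigma)$, for $\sigma\in\M$, are generically the fibres of a reflexive sheaf, which we call a \emph{Gauss--Manin sheaf} (Definition \ref{defi:GM}). The next statement combines Theorem \ref{thm:image} and Corollary \ref{cor:bochner}.

\begin{thm}\label{thm:main2}
Every Gauss--Manin sheaf lies in the image of $\Ll$, and it is semisimple if $\N$ is. Every simple object of $\Pp$ is a direct summand of a Gauss--Manin sheaf with $\N$ simple. If $\N$ is semisimple, the algebraic tensors in the Gauss--Manin sheaf are exactly the invariants of a reductive group acting on a general fibre.
\end{thm}

The last assertion resembles the Bochner principle for compact Ricci-flat K\"ahler manifolds, with the Tannaka group in the role of the holonomy group. Here $\M$ is not compact, and the statement is special to the de Rham structure: the character variety has the same analytification, but many regular functions. In Theorems \ref{thm:connected} and \ref{thm:classical} and Corollary \ref{cor:tensors} we study the groups which occur.

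\begin{thm}\label{thm:main3}
Assume that $G$ is adjoint.
\begin{enumerate}
\item If $g\geq 3$, the Tannaka group of every object of $\Pp$ is connected.
\item Let $V$ be a non-trivial irreducible representation of $\Gd$, and let $g$ be large in terms of $G$ and $V$. The Tannaka group of $\sigma\mapsto H^1_{dR}(X,V_\sigma)$ is the full symplectic group if $V$ is orthogonal, and the full special orthogonal group if $V$ is symplectic. Otherwise it contains the special linear group.
\item If $G$ is simple and $g$ is large, every algebraic tensor field on $\M$ is obtained from the symplectic form and its inverse by tensor operations with constant coefficients.
\end{enumerate}
\end{thm}

No genericity assumption is made on $X$. For tensors of order zero, (3) says that $\M$ has only constant functions. This is known: it appears in Arinkin's work on the four-punctured line (\cite{Ar}), and in the present setting it is an ingredient of \cite[V]{GLC}. Products on the automorphic side of a Hitchin system have been studied, under the name of multiplication kernels, by Kontsevich--Odesskii (\cite{KO}).

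Our proofs use the Geometric Langlands correspondence and Mochizuki's decomposition theorem, and several ideas are adapted from other contexts. Kr\"amer--Weissauer deduce generic vanishing from hard Lefschetz. Their argument needs the eigensheaves to be local systems, which fails on $\Bun$. We apply hard Lefschetz to a Hecke correspondence instead, modelled on the averaging functor of Frenkel--Gaitsgory--Vilonen (\cite{FGV}). The description of the diagonal in Lemma \ref{lemma:diagonal} comes from the theory of chiral homology (\cite{BD2}, \cite{AGKRRV}). The combination of Larsen's alternative with the injectivity of a two-point Abel--Jacobi map is familiar from the commutative theory (\cite{FFK}).

We treat only unramified local systems, and the Tannakian structure is constructed only modulo negligible objects. We do not determine the groups of Theorem \ref{thm:main3}(2) in small genus.

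\section{Local systems and $D$-modules}

This section fixes notation and states the results we quote. The ground field is $\CC$. The symbols $D(-)$ and $\QCoh(-)$ stand for the cocomplete stable $\infty$-categories of $D$-modules and quasi-coherent sheaves, and all functors are derived. A \emph{module} is an object of the heart.

\subsection{Gauss--Manin complexes}

Let $\LS$ be the stack of de Rham $\Gd$-local systems on $X$, and put $n=(g-1)\dim G$. The stack $\LS$ is of finite type and is a local complete intersection of pure dimension $2n$ (\cite[Sect. 2.11]{BD1}). A local system is \emph{irreducible} if it has no flat reduction to a proper parabolic subgroup. Irreducible local systems form a smooth Deligne--Mumford open substack, whose $\CC$-points are closed in $\LS$. As above, $\M$ is one of its connected components.

A finite-dimensional representation $V$ of $\Gd^I$, for a finite set $I$, gives a vector bundle $\V$ on $\LS\times X^I$ with a flat connection along $X^I$. We write $\Gamma_{dR}$ for the $D$-module direct image along $X^I$. For a flat bundle on $X$ it lives in degrees $-1,0,1$.

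\begin{defi}\label{defi:GM}
For a holonomic module $\N$ on $X^I$ we call
$$\Tt(\N,V)=\Gamma_{dR}(X^I,\N\otimes\V)\in\QCoh(\LS)$$
a Gauss--Manin complex. The reflexive hulls of its cohomology sheaves on $\M$ are the Gauss--Manin sheaves. We denote by $\Hh\subset\QCoh(\M)$ the thick subcategory generated by the restrictions of all Gauss--Manin complexes.
\end{defi}

\begin{lemma}\label{lemma:rigid}
Gauss--Manin complexes are perfect. The category $\Hh$ contains $\Oo_{\M}$ and is closed under tensor products and duals.
\end{lemma}

\begin{proof}
A coherent $D$-module lies in the thick subcategory generated by modules induced from vector bundles. For an induced module, $\Gamma_{dR}$ is the coherent direct image of a vector bundle along the projective variety $X^I$, and so is perfect. The case $I=\emptyset$ gives $\Oo$. The K\"unneth formula and duality for proper direct images give
$$\Tt(\N,V)\otimes\Tt(\N',V')\cong\Tt(\N\boxtimes\N',V\boxtimes V'),\qquad
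\Tt(\N,V)^\vee\cong\Tt(\mathbb{D}\N,V^\vee).\qedhere$$
\end{proof}

\subsection{The Geometric Langlands correspondence}

We choose a theta characteristic and use it to identify $D(\Bun)$ with its half-twisted version. Geometric Satake (\cite{MV}) attaches to $V$ a Hecke functor $\mathsf{H}_V:D(\Bun)\to D(\Bun\times X^I)$.

The Whittaker coefficient $\mathrm{coeff}(F)$ is obtained by pulling $F$ back to a stack of twisted bundles for a maximal unipotent subgroup, tensoring with an exponential module, and taking de Rham cohomology. That stack is of finite type and has unipotent stabilizers. Hence $(\mathrm{coeff}\otimes\mathrm{id})\mathsf{H}_V(F)$ is a bounded holonomic complex on $X^I$ whenever $F$ is a holonomic module.

\begin{thm}[\cite{GLC}, \cite{FR}]\label{thm:GLC}
\mbox{}
\begin{enumerate}
\item The category $\QCoh(\LS)$ acts on $D(\Bun)$; we denote the action by $\star$. The object $\Tt(\N,V)$ acts by $F\mapsto\Gamma_{dR}(X^I,\N\otimes\mathsf{H}_V(F))$, up to a normalizing shift, compatibly with permutations of $I$.
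\item There is a $\QCoh(\LS)$-linear equivalence $\mathbb{L}:D(\Bun)\to\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS)$. It identifies the subcategory generated by Eisenstein series from proper parabolics with the objects supported on the reducible locus.
\item The induced functor $\mathbb{L}':D(\Bun)\to\QCoh(\LS)$ has bounded cohomological amplitude and satisfies $\Gamma(\LS,\mathbb{L}'F)\cong\mathrm{coeff}(F)$. It sends the Poincar\'e object $\mathrm{Poinc}$, a holonomic complex, to $\Oo_{\LS}$.
\item For irreducible $\sigma:\mathrm{Spec}\,\CC\to\LS$, the object $\mathbb{L}^{-1}(\sigma_*\CC)$ lies in a single cohomological degree, which does not depend on $\sigma$.
\end{enumerate}
\end{thm}

The amplitude statement is in \cite[I, Sect. 2]{GLC}. Part (4) is due to F{\ae}rgeman--Raskin; see also the introduction of \cite[V]{GLC}.

Let $L:D(\Bun)\to\QCoh(\M)$ be $\mathbb{L}$ followed by restriction to $\M$ and by a shift. Its right adjoint $R$ is continuous and fully faithful. We fix the shift by requiring $R(\sigma_*\CC[-n])$ to be a module.

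A complex on $\Bun$ is \emph{ind-holonomic} if, on every smooth affine chart, its cohomology modules are unions of holonomic submodules. Ind-holonomic complexes are stable under colimits, direct summands and the action of Gauss--Manin complexes.

\begin{lemma}\label{lemma:basic}
\mbox{}
\begin{enumerate}
\item There is a quasi-compact open substack $U\subset\Bun$ such that $L$ factors through restriction to $U$.
\item If $F$ is a holonomic module, then $LF$ is perfect.
\item If $F$ is ind-holonomic, then so is $RLF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The objects in the image of $R$ are cuspidal by Theorem \ref{thm:GLC}(2). All cuspidal objects are $*$-extended from one quasi-compact open substack (\cite[Sect. 1.4]{DG2}). This gives (1) by adjunction.

The induced functor on $D(U)$ has bounded amplitude. It preserves compact objects, because its right adjoint is continuous. For every $k$, a coherent module on $U$ receives a map from a compact object with cone in degrees $\leq -k$ (\cite[Sect. 9.4]{DG1}). So $LF$ is bounded with coherent cohomology, and (2) follows since $\M$ is smooth.

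For (3), put $F_0=F$ and let $F_{k+1}$ be the cone of the counit
$$\bigoplus_P\mathrm{Eis}_{P,!}\mathrm{CT}_{P,*}F_k\to F_k,$$
where $P$ runs over the proper standard parabolics. Both functors preserve ind-holonomicity, as they are compositions of inverse and direct images along maps that are schematic or have unipotent relative stabilizers. The map $F_k\to F_{k+1}$ induces zero on constant terms. Therefore $\mathrm{colim}\,F_k$ is cuspidal, and it is the cuspidal localization of $F$. It is ind-holonomic and has $RLF$ as a direct summand.
\end{proof}

By (1) we may also apply $L$ to objects of $D(U)$.

\subsection{The decomposition theorem}

Semisimplicity of a holonomic module on a stack of finite type can be tested on a smooth cover. We call a holonomic module on $\Bun$ semisimple if it is so on every smooth chart. The intermediate extension of a simple holonomic module on $U$ is an example.

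\begin{thm}[Mochizuki, \cite{Mo}]\label{thm:mochizuki}
Let $f$ be a projective morphism of varieties, $\eta$ the class of a relatively ample line bundle, and $F$ a semisimple holonomic module. Then $f_*F$ is the sum of its shifted cohomology modules, these are semisimple, and $\eta^j:H^{-j}f_*F\to H^jf_*F$ is an isomorphism for all $j\geq0$.
\end{thm}

Let $F$ and $\N$ be semisimple. Up to a shift, $\Tt(\N,V)\star F$ is the direct image of a module on an iterated Hecke stack which is projective over $\Bun$. Smooth locally this module is a sum of external products of $F$, $\N$ and intersection cohomology modules of Schubert varieties. Hence $\Tt(\N,V)\star F$ has semisimple cohomology modules.

If $\N$ is a flat bundle, we may first push forward along the small map to the Beilinson--Drinfeld Hecke stack over $X^I$. The result is again a semisimple module. This second model carries the action of permutations of $I$.

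\section{Perfect complexes}

Here we collect three lemmas on perfect complexes. They do not involve $\Bun$, and can be consulted when they are needed in Section \ref{sec:convolution}.

\subsection{Schur functors}

Let $S_\lambda$ be the Schur functor of a partition $\lambda$. Suppose that a complex of vector spaces has even cohomology of dimension $p$ and odd cohomology of dimension $q$. Then $S_\lambda$ annihilates it if and only if $\lambda_{p+1}>q$ (\cite[Cor. 1.9]{De2}).

Fix $\sigma\in\M(\CC)$. Let $S$ be its finite automorphism group, $i:BS\to\LS$ the corresponding closed immersion, and $T=H^1(X,\check{\mathfrak g}_\sigma)$ the tangent space. For $K\in\QCoh(\M)$ the graded vector space
$$B^\bullet(K)=H^\bullet(\sigma^*K)\cong\Ext^{\bullet+2n}(\sigma_*\CC,K)$$
is a module over $\Ext^\bullet(\sigma_*\CC,\sigma_*\CC)=\Lambda^\bullet T\rtimes S$. If $K$ is perfect, we can represent it \'etale locally by a complex of free modules whose differential vanishes at $\sigma$. A vector $x\in T$ then acts, up to sign, by the derivative of this differential in the direction $x$.

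\begin{lemma}\label{lemma:skyscraper}
Let $V$ be a faithful representation of $\Gd$, and put $E=V_\sigma$ and $C=\Tt(E^\vee,V)[-1]$. There is a partition $\lambda$ such that
$$S_\lambda C\cong i_*W\oplus Q',$$
where $W$ is a non-zero finite-dimensional graded representation of $S$ and $\sigma\notin\supp Q'$.
\end{lemma}

\begin{proof}
We have $B^\bullet(C)=H^\bullet(X,\End E)$, in degrees $0,1,2$. Let $p$ and $q$ be the dimensions of its even and odd parts. Let $\lambda$ be the rectangle with $p$ rows of length $q$. Then $B^\bullet(S_\lambda C)=S_\lambda B^\bullet(C)$ is non-zero.

A non-zero $x\in T$ acts on $B^\bullet(C)$ as a differential, given by cup product. It sends $\mathrm{id}_E$ to the image of $x$ in $H^1(X,\End E)$. This image is non-zero, since $\check{\mathfrak g}$ is a direct summand of $\End V$. The cohomology of $x$ on $B^\bullet(C)$ therefore has dimensions $p-s$ and $q-s$ for some $s\geq1$. As $\lambda_{p-s+1}=q>q-s$, the differential induced by $x$ on $S_\lambda B^\bullet(C)$ is exact.

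A finite graded $\Lambda^\bullet T$-module on which every non-zero $x\in T$ is exact is free (\cite[Sect. 3]{AAH}). Choose a graded $S$-stable space of free generators of $\Ext^\bullet(\sigma_*\CC,S_\lambda C)$. It defines a morphism $i_*W\to S_\lambda C$ which induces an isomorphism on $B^\bullet$. By Nakayama's lemma it is an isomorphism near $\sigma$. So $\sigma$ is open and closed in $\supp S_\lambda C$, and the complex splits accordingly.
\end{proof}

Let $\widehat{\Hh}\subset\QCoh(\M)$ be the subcategory generated by $\Hh$ under colimits. It is closed under tensor products.

\begin{lemma}\label{lemma:localization}
Let $K\in\Hh$. Assume that the open substack $\iota:\M^\circ\to\M$ on which $K$ is a vector bundle in degree zero is non-empty. Then $\iota_*\Oo_{\M^\circ}\in\widehat{\Hh}$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $K$. Every fibre of $K$ has even and odd dimensions $r+s$ and $s$ for some $s\geq0$. If $s=0$, a minimal complex at that point has only even terms, so its differential is zero. It is then concentrated in degree zero, because this holds generically. Thus $\M^\circ$ is the locus $s=0$, and its complement is the support of $Q=\Lambda^{r+1}K\in\Hh$.

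Let $N$ be the cone of $Q^\vee\otimes Q\to\Oo$, and let $N_\infty\in\widehat{\Hh}$ be the colimit of $\Oo\to N\to N^{\otimes2}\to\cdots$. It restricts to $\Oo$ on $\M^\circ$. The map $\Oo\to N$ becomes zero after tensoring with $Q$, so $Q\otimes N_\infty=0$. Hence $N_\infty$ has no local cohomology along $\supp Q$, which means that $N_\infty\cong\iota_*\iota^*N_\infty$.
\end{proof}

\subsection{The diagonal}

For representations $V,V'$ of $\Gd^I$, let $\V\boxtimes\V'$ be the bundle on $\LS\times\LS\times X^I$ with fibre $V_\sigma\otimes V'_{\sigma'}$ over $(\sigma,\sigma')$.

\begin{lemma}\label{lemma:diagonal}
The object $\Delta_*\Oo_{\LS}$ lies in the subcategory of $\QCoh(\LS\times\LS)$ generated under shifts and colimits by the complexes $\Gamma_{dR}(X^I,\V\boxtimes\V')$.
\end{lemma}

\begin{proof}
Let $\pi:X_{dR}\times\LS\times\LS\to\LS\times\LS$ be the projection. Since $X$ is smooth and projective, $\pi^*$ has a left adjoint $\pi_\natural$, which is a shift of $\Gamma_{dR}$. The functor induced by $\pi^*$ on commutative algebras therefore has a left adjoint $\int$. It preserves colimits, commutes with base change, and satisfies $\int\Sym\mathcal{W}=\Sym\pi_\natural\mathcal{W}$.

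Regard $\Oo(\Gd)$ as a commutative algebra in representations of $\Gd\times\Gd$, and let $\mathcal{A}$ be its twist by the universal pair of local systems. An isomorphism between two families of local systems over an algebra $A$ is the same thing as an algebra map from the pull-back of $\mathcal{A}$ to $\pi^*A$. Hence $\Delta_*\Oo=\int\mathcal{A}$.

The bar resolution presents $\Oo(\Gd)$ as the geometric realization of free algebras on sums of representations $V\boxtimes V'$. Forgetting the algebra structure commutes with geometric realizations. So $\Delta_*\Oo$ is a colimit of sums of symmetric powers of sums of complexes $\pi_\natural(\V\boxtimes\V')$. Symmetric powers are retracts of tensor powers, and the K\"unneth formula finishes the proof.
\end{proof}

\section{Convolution}\label{sec:convolution}

We would like to define the convolution of $F$ and $F'$ as $R(LF\otimes LF')$. For this to work, the complex must be holonomic and concentrated in degree zero, up to negligible objects. We treat the degree first.

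\subsection{Transforms in codimension one}

\begin{prop}\label{prop:bundle}
Let $F$ be a holonomic module on $\Bun$. Outside a closed substack of $\M$ of codimension at least two, $LF$ is a vector bundle placed in degree zero.
\end{prop}

\begin{proof}
The module $F|_U$ has finite length, and the assertion is stable under extensions. By Lemma \ref{lemma:basic}(1) we may therefore assume that $F$ is semisimple. Stratify $\M$ by finitely many smooth locally closed substacks on which the cohomology of the fibres of $LF$ has constant dimension in each degree. Let $\sigma$ be a point of a stratum $Z$ of codimension at most one. It suffices to show that $B^\bullet(LF)$ lies in degree zero. Assume that it is non-zero, and let $b_-$ and $b_+$ be its lowest and highest degrees.

We use the notation of Lemma \ref{lemma:skyscraper}. The local system $E$ is semisimple, since the Zariski closure of the monodromy of $\sigma$ lies in no proper parabolic and is therefore reductive. Put $\Psi(F')=i_*W\star F'$ for $F'\in D(\Bun)$. For a representation $N$ of $S$ put $A(N)=R(i_*N[-n])$. By Theorem \ref{thm:GLC}(4), $A$ is a fully faithful functor from representations to modules. Since $\sigma$ is closed in $\LS$ we have $\Psi(F')=R(i_*W\otimes LF')$. Thus, naturally in $F'$,
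\begin{equation}\label{eqn:psi}
H^j\Psi(F')=A\Big(\bigoplus_{a+b=j+n}W^a\otimes B^b(LF')\Big).
\end{equation}

Let $d=|\lambda|$. The functor $C^{\otimes d}\star-$ is a direct image from a Beilinson--Drinfeld Hecke stack over $X^d$. Choose a line bundle on this stack which is relatively ample over $U$, for instance a determinant bundle twisted by a sufficiently ample bundle on $X^d$. Tensoring its conjugates, we may assume that its class $\eta$ is invariant under the symmetric group.

Cup product with $\eta$ is a natural transformation of degree two of $C^{\otimes d}\star-$. It commutes with the symmetric group, and so it acts on $S_\lambda C\star-$. It respects the decomposition $\Psi\oplus(Q'\star-)$, because the two summands have disjoint supports in $\LS$. By Theorem \ref{thm:mochizuki} there is an integer $c$ such that
$$\eta^j:H^{c-j}\Psi(F')\to H^{c+j}\Psi(F')$$
is an isomorphism for all $j\geq0$ and all semisimple $F'$. It is enough to know this over $U$, as both sides are $*$-extended from $U$.

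Let $w_-$ and $w_+$ be the extreme degrees of $W$. By \eqref{eqn:psi}, hard Lefschetz gives
$$b_-+b_++w_-+w_+=2c+2n.$$
So $b_-+b_+$ has the same value for all semisimple modules whose transform has a non-zero fibre at $\sigma$. Any non-zero $H^j\Psi(F)$ is such a module. It has the form $A(N)$, and by the Koszul resolution the fibre of its transform $i_*N[-n]$ has extreme degrees $-n$ and $n$. Therefore $b_-+b_+=0$.

Next, hard Lefschetz in the extreme degrees gives an isomorphism
$$W^{w_-}\otimes B^{b_-}(LF)\to W^{w_+}\otimes B^{b_+}(LF).$$
Choose bases of $W^{w_\pm}$. The matrix entries of this map are values of natural transformations $B^{b_-}L\to B^{b_+}L$ defined on all of $D(\Bun)$. Both functors invert the unit $F'\to RLF'$, so these come from natural transformations $B^{b_-}\to B^{b_+}$ on $\QCoh(\M)$. By Yoneda's lemma they are elements of $\Lambda^{b_+-b_-}T\otimes\CC[S]$. It follows that $\Lambda^{b_+-b_-}T$ acts non-trivially on $B^\bullet(LF)$.

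Finally, the differential of a minimal complex for $LF$ at $\sigma$ vanishes along $Z$, by the choice of the stratification. So $T_\sigma Z$ acts by zero, and the action factors through $\Lambda^\bullet(T/T_\sigma Z)$. We obtain $2b_+=b_+-b_-\leq\codim Z\leq1$, and hence $b_\pm=0$.
\end{proof}

Let $\xi$ be a point of codimension at most one in an \'etale chart of $\M$, and write $L_\xi F$ for the stalk of $LF$ at $\xi$.

\begin{cor}\label{cor:exact}
If $F$ is an ind-holonomic module, $L_\xi F$ is a flat $\Oo_\xi$-module in degree zero. If $F$ is an ind-holonomic complex, $H^k(L_\xi F)=L_\xi(H^kF)$ for all $k$.
\end{cor}

\begin{proof}
On $U$ an ind-holonomic module is the filtered union of its holonomic submodules, and $L$ is continuous. This gives the first assertion. The second follows from the first, because $L$ has bounded amplitude.
\end{proof}

In particular the negligible modules form a Serre subcategory. We let $\Pp$ be the quotient of $\Hol(\Bun)$ by it. This is also the corresponding quotient of $\Hol(U)$. So the objects of $\Pp$ have finite length, and its simple objects have endomorphism ring $\CC$. The transform of a negligible module vanishes outside codimension two, and hence $\Ll$ descends to $\Pp$. The generic fibre of $\Ll$ is exact and faithful.

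\subsection{The Tannakian category}

\begin{prop}\label{prop:holonomic}
If $F$ is a holonomic module, then $LF\in\Hh$. If $K\in\widehat{\Hh}$, then $RK$ is ind-holonomic.
\end{prop}

\begin{proof}
Apply to $\mathbb{L}'F$ the integral transform with kernel $\Gamma_{dR}(X^I,\V\boxtimes\V')$. The result is $\Gamma_{dR}(X^I,\N\otimes\V')$, where $\N=\Gamma(\LS,\mathbb{L}'F\otimes\V)\in D(X^I)$. By Theorem \ref{thm:GLC}, $\N$ is a shift of $(\mathrm{coeff}\otimes\mathrm{id})\mathsf{H}_V(F)$, and so it is bounded and holonomic.

Integral transforms commute with colimits in the kernel, since $\Gamma(\LS,-)$ is continuous (\cite{DG1}). The kernel $\Delta_*\Oo$ gives the identity functor. Lemma \ref{lemma:diagonal} therefore shows that $LF\in\widehat{\Hh}$. Now $LF$ is compact, and $\widehat{\Hh}$ is generated by the compact objects in the thick subcategory $\Hh$. Hence $LF\in\Hh$ (\cite[Lemma 2.2]{Ne}).

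For the second assertion, note that $\Tt(\N,V)|_{\M}$ is a shift of $L(\Tt(\N,V)\star\mathrm{Poinc})$. Its image under $R$ is ind-holonomic by Lemma \ref{lemma:basic}(3). The general case follows from the continuity of $R$.
\end{proof}

\begin{lemma}\label{lemma:hull}
For every $K\in\Hh$ there is $F\in\Pp$ with $\Ll F\cong H^0(K)^{\vee\vee}$.
\end{lemma}

\begin{proof}
The module $F'=H^0(RK)|_U$ is ind-holonomic. By Corollary \ref{cor:exact} we have $L_\xi F'=H^0(K)_\xi$ for all $\xi$ of codimension at most one. The generic rank is finite, so some holonomic submodule $F\subset F'$ has the same generic transform as $F'$. Then $L_\xi(F'/F)$ is both flat and torsion, and therefore zero. So the generic isomorphism between $H^0(LF)$ and $H^0(K)$ extends over all points of codimension one. It thus identifies the reflexive hulls.
\end{proof}

\begin{lemma}\label{lemma:full}
The functor $\Ll:\Pp\to\Refl(\M)$ is fully faithful.
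\end{lemma}

\begin{proof}
Only fullness remains to be shown. Let $F,F'$ be holonomic modules and $\phi:\Ll F\to\Ll F'$ a morphism. Let $\iota:\M^\circ\to\M$ be the locus where $LF\oplus LF'$ is a vector bundle in degree zero. Put
$$K=\iota_*\iota^*LF'=\iota_*\Oo\otimes LF'.$$
By Lemma \ref{lemma:localization} and Proposition \ref{prop:holonomic}, $K$ lies in $\widehat{\Hh}$ and $RK$ is ind-holonomic.

The restriction of $\phi$ to $\M^\circ$ defines a map $LF\to K$, and we also have the natural map $LF'\to K$. By adjunction we obtain maps of modules
$$\alpha:F\to H^0(RK),\qquad\beta:F'\to H^0(RK).$$
Both land in the holonomic submodule $F''=\alpha(F)+\beta(F')$. By Corollary \ref{cor:exact}, $\beta$ induces an isomorphism of generic transforms. Hence $\beta:F'\to F''$ is invertible in $\Pp$. The morphism $\Ll(\beta^{-1}\alpha)$ agrees with $\phi$ generically, and so everywhere.
\end{proof}

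\begin{thm}\label{thm:tannaka}
There is a symmetric monoidal structure $*$ on $\Pp$ for which $\Ll$ is a fully faithful tensor functor, and $(\Pp,*)$ is a Tannakian category over $\CC$. The object $F*F'$ is represented by any sufficiently large holonomic submodule of
$$H^0R(LF\otimes LF')|_U.$$
\end{thm}

\begin{proof}
The category $\Refl(\M)$ is the filtered colimit of the categories of vector bundles on open substacks with complement of codimension at least two. It is therefore rigid and symmetric monoidal. By Lemma \ref{lemma:full} we may regard $\Pp$ as a full subcategory of it.

Let $F,F'$ be holonomic. The complexes $\Oo$, $(LF)^\vee$ and $LF\otimes LF'$ belong to $\Hh$, by Proposition \ref{prop:holonomic} and Lemma \ref{lemma:rigid}. By Proposition \ref{prop:bundle}, the reflexive hulls of their zeroth cohomology sheaves are the unit, the dual of $\Ll F$, and the tensor product of $\Ll F$ and $\Ll F'$. Lemma \ref{lemma:hull} shows that all three lie in $\Pp$, and its proof gives the stated representative.

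So $\Pp$ is a rigid abelian tensor category. Its unit has rank one, is therefore simple, and has endomorphism ring $\CC$. The fibre at a geometric generic point of $\M$ is an exact faithful tensor functor to vector spaces over an extension of $\CC$. Hence $\Pp$ is Tannakian.
\end{proof}

By \cite[Cor. 6.20]{De1}, the Tannakian subcategory generated by an object of $\Pp$ is the category of representations of a complex linear algebraic group. This is the \emph{Tannaka group} of the object. It is reductive precisely when the object is semisimple. From now on we identify $\Pp$ with its image under $\Ll$.

\subsection{Gauss--Manin sheaves}

\begin{thm}\label{thm:image}
The Gauss--Manin sheaves of $\Tt(\N,V)$ belong to $\Pp$, and are semisimple if $\N$ is. Every simple object of $\Pp$ is a direct summand of a Gauss--Manin sheaf with $\N$ simple.
\end{thm}

\begin{proof}
Represent the unit of $\Pp$ by the intermediate extension $\mathbf{1}$ of a simple module on $U$. The transform of $\Tt(\N,V)\star\mathbf{1}$ agrees with $\Tt(\N,V)|_{\M}$ outside codimension two. By Corollary \ref{cor:exact}, the Gauss--Manin sheaves are the sheaves $\Ll H^k(\Tt(\N,V)\star\mathbf{1})$. If $\N$ is semisimple, so are these modules, by Theorem \ref{thm:mochizuki}.

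By Lemmas \ref{lemma:hull} and \ref{lemma:full}, $h(K)=H^0(K)^{\vee\vee}$ defines a functor $\Hh\to\Pp$. It is cohomological, since exactness in $\Pp$ can be tested at the generic point. Consider the objects $K$ such that every composition factor of every $h(K[k])$ is a summand of a Gauss--Manin sheaf with $\N$ simple. They form a thick subcategory. By the first paragraph it contains the complexes $\Tt(\N,V)|_{\M}$ with $\N$ simple, and these generate $\Hh$. So it contains $LF$ for every holonomic $F$, and $h(LF)=\Ll F$.
\end{proof}

\begin{cor}[Bochner principle]\label{cor:bochner}
Let $\Ee$ be a Gauss--Manin sheaf with $\N$ semisimple, let $\M^\circ$ be the locus where it is locally free, and let $\sigma\in\M^\circ(\CC)$. There is a reductive subgroup $H\subset\mathrm{GL}(\Ee_\sigma)$ such that evaluation at $\sigma$ gives isomorphisms
$$H^0\big(\M^\circ,\Ee^{\otimes a}\otimes(\Ee^\vee)^{\otimes b}\big)\cong
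\big(\Ee_\sigma^{\otimes a}\otimes(\Ee_\sigma^\vee)^{\otimes b}\big)^H$$
for all $a,b\geq0$.
\end{cor}

\begin{proof}
The Tannakian subcategory generated by $\Ee$ is semisimple. Its objects are thus direct summands of sums of tensor powers of $\Ee$ and $\Ee^\vee$, and they are locally free on $\M^\circ$. So the fibre at $\sigma$ is a fibre functor. Let $H$ be its automorphism group. The complement of $\M^\circ$ has codimension at least two, and the claim follows from the full faithfulness of $\Ll$.
\end{proof}

The tangent bundle of $\M$ is $\Tt(\Oo_X,\check{\mathfrak g})|_{\M}$. The corollary applies to it with $\M^\circ=\M$, for every semisimple $G$ and every $g\geq2$.

\section{Tannaka groups}

In this section $G$ is adjoint, so that $\Gd$ is simply connected. We will use twice that, for any semisimple group, the bundles which are not stable form a substack of codimension at least $g-1$. This follows by applying Riemann--Roch to the stacks of destabilizing parabolic reductions.

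\subsection{Connectedness}

\begin{thm}\label{thm:connected}
If $g\geq3$, the Tannaka group of every object of $\Pp$ is connected.
\end{thm}

\begin{proof}
Non-abelian Hodge theory (\cite{Si}) identifies $\M$, as a topological orbifold, with a component of the smooth stack of stable $\Gd$-Higgs bundles. This stack is connected. It contains the cotangent bundle of the stack $\Bun^s_{\Gd}$ of stable bundles as a dense Zariski open substack. So $\pi_1(\M)$ is a quotient of $\pi_1(\Bun^s_{\Gd})$. Since $g-1\geq2$, the latter group equals
$$\pi_1(\Bun_{\Gd})=\pi_0\,\mathrm{Map}(X,\Gd),$$
which is trivial because $\Gd$ is $2$-connected.

Let $\Gamma$ be a finite quotient of a Tannaka group. The algebra of functions on $\Gamma$ gives a commutative algebra $\mathcal{A}$ in $\Pp$, of rank $|\Gamma|$ and with non-degenerate trace form. On the locus $\M^\circ$ where it is locally free, $\mathcal{A}$ defines a finite \'etale cover. By full faithfulness $H^0(\M^\circ,\mathcal{A})=\Oo(\Gamma)^\Gamma=\CC$, so the cover is connected. But $\M^\circ$ is simply connected, since its complement has codimension at least two. Hence $\Gamma$ is trivial.
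\end{proof}

\subsection{Classical groups and tensor fields}

For a curve in its Jacobian, the Tannaka group is controlled by the Abel--Jacobi map on pairs of points. We will use two-point Hecke modifications of a general bundle in its place. The following lemma provides the required injectivity.

\begin{lemma}\label{lemma:automorphisms}
Fix $d\geq0$, put $r=(\dim G)^2$, and assume that $g>r(2d+1)$. Let $P$ be a general $G$-bundle. If $\phi$ is a rational automorphism of $P$ and the poles of $\Ad\phi$ are bounded by an effective divisor $D$ of degree $d$, then $\phi=1$.
\end{lemma}

\begin{proof}
The triples $(P,D,\phi)$ with $P$ stable and $\phi\neq1$ form a stack of finite type. Suppose that it dominates a component of $\Bun$. By generic smoothness, there is a triple such that every first order deformation of $P$ extends to a deformation of the triple. A first order deformation of $D$ is contained in $2D$. So $\Ad\phi$ deforms, as a section of $\End(\ad P)(2D)$, along every class in $H^1(X,\ad P)$. This says that the map of sheaves
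$$\psi:\ad P\to\End(\ad P)(2D),\qquad x\mapsto[\ad x,\Ad\phi],$$
induces zero on $H^1$. We have $\psi(x)=\ad(x-\Ad\phi(x))\circ\Ad\phi$, so $\psi\neq0$ because $G$ is adjoint.

By Serre duality, all sections of $\mathcal{F}=\End(\ad P)\otimes\Omega^1_X(-2D)$ lie in the kernel of the transpose of $\psi$. This kernel has rank at most $r-1$. The bundle $\mathcal{F}$ is semistable of slope $2g-2-2d$, so the Harder--Narasimhan slopes of the kernel are at most $2g-2$. Clifford's theorem for semistable bundles gives $h^0(\mathcal{F})\leq(r-1)g$. Riemann--Roch gives $h^0(\mathcal{F})\geq r(g-1-2d)$. These inequalities contradict the assumption on $g$.
\end{proof}

\begin{thm}\label{thm:classical}
Let $V$ be a non-trivial irreducible representation of $\Gd$. Let $\Ee$ be the Gauss--Manin sheaf with general fibre $H^1_{dR}(X,V_\sigma)$, and $H$ its Tannaka group. There is $g_0$, depending only on $G$ and $V$, such that for $g\geq g_0$:
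\begin{enumerate}
\item $H=\mathrm{Sp}(\Ee_\sigma)$ if $V$ is orthogonal;
\item $H=\mathrm{SO}(\Ee_\sigma)$ if $V$ is symplectic;
\item $H\supset\mathrm{SL}(\Ee_\sigma)$ if $V$ is not self-dual.
\end{enumerate}
\end{thm}

\begin{proof}
Put $a=\dim(V\otimes V)^{\Gd}\in\{0,1\}$ and $\mathcal{B}=\End_H(\Ee_\sigma^{\otimes2})$. The group $H$ is reductive by Theorem \ref{thm:image}, so the algebra $\mathcal{B}$ is semisimple. We will show that
\begin{equation}\label{eqn:moment}
\dim\mathcal{B}\leq2+a.
\end{equation}
This implies the theorem. Indeed, if $V$ is self-dual, the cup product is a non-degenerate form on $\Ee$ whose symmetry is opposite to that of the form on $V$. By full faithfulness $H$ preserves it. The lower bound $\dim\mathcal{B}\geq2+a$ is then automatic in all cases. Larsen's alternative (\cite[Thm. 1.1.6]{Ka}) says that, in the case of equality, either $H$ is finite modulo scalars or it contains the relevant group $\mathrm{Sp}$, $\mathrm{SO}$ or $\mathrm{SL}$. By Theorem \ref{thm:connected}, the first possibility would force $H$ to consist of scalars, contradicting \eqref{eqn:moment}. Connectedness also excludes the full orthogonal group.

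\emph{Step 1: the algebra $\mathcal{B}$ acts faithfully on Hecke transforms.}
Put $C=\Tt(\Oo_X,V)$. Let $\LS^\circ$ be the open locus of irreducible $\sigma$ such that neither $V_\sigma$ nor $V_\sigma^\vee$ has a non-zero flat section. On it $C$ is a vector bundle in degree zero.

The monodromy of a point outside $\LS^\circ$ lies in a proper parabolic, or in the stabilizer of a non-zero vector of $V$ or $V^\vee$. Such $2g$-tuples of elements of $\Gd$ form a set of dimension at most $2g(\dim G-1)+\dim G+\dim V$. The representation variety has pure dimension $(2g-1)\dim G$. So for large $g$ the complement of $\LS^\circ$ has codimension at least six.

The stack $\LS$ is connected (\cite{Li}) and Cohen--Macaulay. It follows that $\LS^\circ$ is connected and dense, and so is contained in $\M$. The complex $(C^\vee)^{\otimes2}\otimes C^{\otimes2}$ has Tor-amplitude in $[-4,4]$, so its local cohomology along the complement of $\LS^\circ$ vanishes in degrees $\leq1$. Therefore
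$$\End_{\LS}(C^{\otimes2})=\End_{\LS^\circ}(\Ee^{\otimes2})=\mathcal{B}.$$

We claim that for every non-zero $F\in D(\Bun)$ the homomorphism $\mathcal{B}\to\End(C^{\otimes2}\star F)$ is injective. Otherwise its kernel contains a non-zero idempotent, which defines a summand $Q$ of $C^{\otimes2}$ with $Q\star F=0$. The rank of $Q$ is a non-zero constant. So $\Oo$ is a summand of $Q^\vee\otimes Q$, and $F=0$.

\emph{Step 2: the choice of $F$.}
Let $P$ be a general $G$-bundle, and let $F$ be the $*$-direct image of $\CC$ under $P:\mathrm{Spec}\,\CC\to\Bun$. By base change, and up to a shift,
$$C^{\otimes2}\star F=f_*\mathcal{S}.$$
Here $\mathcal{S}$ is the Satake module of $V\boxtimes V$, which is the intersection cohomology module of a projective variety $Y\to X^2$ of modifications of $P$ at two points. The map $f:Y\to\Bun$ sends a modification to the modified bundle.

The dimension of $Y$ does not depend on $g$. If $g-1>\dim Y$, then $f$ lands in the stable locus for general $P$. This locus is separated, so $f$ is proper as a map to it. Direct image from an open substack is fully faithful, so we may compute $\End(f_*\mathcal{S})$ on the stable locus.

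An isomorphism $f(y)\cong f(y')$ gives a rational automorphism of $P$ whose poles have degree bounded in terms of $V$. For large $g$ it is the identity, by Lemma \ref{lemma:automorphisms}. So the bundles $f(y)$ have no non-trivial automorphisms. Moreover, $f(y)\cong f(y')$ if and only if $y$ and $y'$ define the same modification at every point of $X$.

\emph{Step 3: the decomposition of $f_*\mathcal{S}$.}
We pass to perverse sheaves and estimate stalks. Let $d_\mu$ be the dimension of the Schubert cell of type $\mu$, and let $\mathrm{IC}_V$ be the Satake sheaf of $V$. Its stalks on the cell of type $\mu$ lie in degrees $\leq-d_\mu$, with strict inequality except on the open cell. By parity, its stalk at the trivial modification lies in degrees $\leq-2$. Over $(x,y)\in X^2$ the sheaf $\mathcal{S}$ restricts to $\mathrm{IC}_V\boxtimes\mathrm{IC}_V[2]$ if $x\neq y$, and to $\mathrm{IC}_{V\otimes V}[2]$ if $x=y$. The points of $f(Y)$ are of three kinds.

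\begin{enumerate}
\item[(a)] The modification is non-trivial at two points, with types $\mu$ and $\nu$. These form a set of dimension $d_\mu+d_\nu+2$, over which $f$ has finite fibres. Except on the open stratum, the stalks of $f_*\mathcal{S}$ lie in degrees $<-d_\mu-d_\nu-2$. Over the open stratum $f$ has degree two, and the stalks lie in degree $-\dim Y$.

\item[(b)] The modification is non-trivial at exactly one point $x$, with type $\mu$. These form a set of dimension $d_\mu+1$. The fibre of $f$ embeds in $(\{x\}\times X)\cup(X\times\{x\})$. Away from $(x,x)$ the stalks of $\mathcal{S}$ on this curve lie in degrees $\leq-d_\mu-4$. At $(x,x)$ they lie in degrees $\leq-d_\mu-2$. So the stalk of $f_*\mathcal{S}$ lies in degrees $\leq-d_\mu-2$.

\item[(c)] The modification is trivial. The fibre embeds in $X^2$. Off the diagonal the stalks of $\mathcal{S}$ lie in degrees $\leq-6$. On the diagonal they lie in degrees $\leq-2$, and have dimension $a$ in degree $-2$. So the stalk of $f_*\mathcal{S}$ lies in degrees $\leq0$, and has dimension at most $a$ in degree $0$.
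\end{enumerate}

By the decomposition theorem and hard Lefschetz, a summand of $f_*\mathcal{S}$ with support $Z$ forces a non-zero stalk in some degree $\geq-\dim Z$ at a general point of $Z$. If the summand is not perverse, it forces one in a degree $>-\dim Z$. The estimates therefore show that $f_*\mathcal{S}$ is perverse. It is the sum of at most $a$ copies of the skyscraper at $P$ and of the intermediate extension of the rank two local system of a connected double cover. This local system is the sum of two non-isomorphic local systems of rank one. Hence $\dim\End(f_*\mathcal{S})\leq2+a$, and \eqref{eqn:moment} follows from Step 1.
\end{proof}

\begin{cor}\label{cor:tensors}
Let $G$ be simple and let $g$ be sufficiently large in terms of $G$. Let $\omega$ be the symplectic form of $\M$. Then $H^0(\M,(\Omega^1_{\M})^{\otimes k})$ vanishes for odd $k$. For even $k$ it is spanned over $\CC$ by the tensors obtained from $\omega^{\otimes k/2}$ by permuting the factors.
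\end{cor}

\begin{proof}
The adjoint representation is irreducible and orthogonal. Its Gauss--Manin sheaf is the tangent bundle, and the cup product is $\omega$. By Theorem \ref{thm:classical} the Tannaka group is $\mathrm{Sp}_{2n}$. Now apply Corollary \ref{cor:bochner} and the first fundamental theorem of invariant theory for the symplectic group.
\end{proof}

Since $\omega$ identifies the tangent and cotangent bundles, this completes the proof of Theorem \ref{thm:main3}.

\end{document}
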